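\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The Relative Bound for Equiangular Lines Is Asymptotically Sharp\\ for Every Odd Reciprocal Angle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $s_\alpha(r)$ be the largest number of equiangular lines in $\R^r$ with common angle $\arccos\alpha$. When $a=1/\alpha$ is an odd integer, we determine $s_\alpha(r)$ asymptotically on almost the whole range $r<a^2$ of the classical relative bound:
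\[
s_{1/a}(r)~=~r+(1+o(1))\frac{r^2}{a^2-r}\qquad\text{if } r/a\to\infty \text{ and } r\le a^2-a^{21/11}.
\]
No further arithmetic condition on $a$ or $r$ is needed. We also prove that $s_{1/a}(r)$ has order $\max\{a^4,r\}$ for every large odd $a$ and all $r\ge a^{3.525}$. Our constructions give a converse to the upper bounds of Neumann, Lemmens--Seidel and Balla: $s_\alpha(r)/r\to\infty$ if and only if $1/\alpha$ is eventually an odd integer, $r\ge(1-o(1))\alpha^{-2}$ and $r=o(\alpha^{-4})$. The main tool transfers any one equiangular set to every sufficiently large odd value of $1/\alpha$, with asymptotically no loss in $\alpha^2$ times the number of lines or in $\alpha^2$ times the dimension.
\end{abstract}

\section{Introduction}\label{sec:intro}

The subject of this paper is a question of \citet{LS}.

\bigskip\noindent
{\bf Problem Statement.} Given a dimension $r$ and a number $0<\alpha<1$, how many lines through the origin of $\R^r$ can meet pairwise at the angle $\arccos\alpha$?

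\begin{definition}
A set of unit vectors in $\R^r$ is \emph{equiangular with angle $\alpha$} if any two of them have inner product $\pm\alpha$. We write $s_\alpha(r)$ for the largest size of such a set, and $s(r)=\max_\alpha s_\alpha(r)$.
\end{definition}

One always has $s_\alpha(r)\ge r$, and Neumann showed that $s_\alpha(r)\le 2r$ unless $1/\alpha$ is an odd integer. The essential case is therefore the following.

\bigskip\noindent
{\bf Problem Statement$\mathbf{'}$.} For an odd integer $a$, how does $s_{1/a}(r)$ depend on $a$ and $r$?

\bigskip\noindent
{\bf Motivation.}
Using pillar decompositions and semidefinite programming, \citet{KT} bounded $s(r)$ for $44\le r\le400$. In each dimension their bound is one of the two expressions
\begin{equation}\label{eq:two}
\frac{r(a^2-1)}{a^2-r}\qquad\text{and}\qquad\frac{(a^2-1)(a^2-2)}{2}
\end{equation}
for a suitable odd $a$, and they conjectured that this pattern continues. \citet{GY} proved a bound of this kind for all $r\ge359$. Both expressions are now known to bound $s_{1/a}(r)$ for each $a$ separately. The first is the \emph{relative bound}, valid for $r<a^2$ \citep{vLS,LS}. The second holds up to $r\approx a^4/4$, after which $s_{1/a}(r)\le2r$ \citep{Balla}.

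The problem is solved when $r$ is very large compared with $a$. Following \citet{BDKS}, \citet{JTYZZ} proved that $s_{1/a}(r)=\lfloor (a+1)(r-1)/(a-1)\rfloor$ for $r\ge r_0(a)$. \citet{BB} lowered the threshold to an exponential in a power of $a$. They also showed that $s_{1/a}(r)=(1+o(1))r$ when $a\to\infty$ and $r$ is superpolynomial in $a$.

The sets with more than $2r$ lines, however, all lie in the polynomial range governed by \eqref{eq:two}. There, matching constructions have been available only for special parameters. The relative bound is attained exactly by equiangular tight frames, whose existence depends on divisibility conditions and on the existence of designs; see the tables of \citet{FM}. For instance, the Steiner frames \citep{GS,FMT} and their complements have $r/a^2$ near $1-1/k$ or $1/k$, with $k$ an integer. The second bound has the right order of magnitude at the exponentially sparse angles of \citet{deCaen}. It also has the right order when $(a+1)/2$ is a prime power and $r\ge Ca^3$, as \citet{Balla} deduced from graphs of Metz. This leaves open whether a general odd $a$ obeys stronger upper bounds, for example through an arithmetic refinement of Neumann's theorem. Table~\ref{tab} shows what we prove about this.

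\begin{table}[h]
\centering
\caption{The function $s_{1/a}(r)$ for large odd $a$}\label{tab}
\medskip
\begin{tabular}{c||c|c}
dimension & known upper bound & this paper, for all odd $a$\\ \hline\hline
$r/a\to\infty$, \ $r\le a^2-a^{21/11}$ & relative bound & asymptotically sharp\\
$a^2-a^{21/11}\le r\le a^{3.525}$ & \eqref{eq:two} & at least $c\,a^{1/11}r$ lines\\
$r\ge a^{3.525}$ & $\max\{\binom{a^2-1}{2},2r\}$ & sharp up to a constant factor
\end{tabular}
\end{table}

\noindent
{\bf Contributions.} There are three parts.
\begin{itemize}
\item[(C1)] We give a construction that changes the angle of an equiangular set (Theorem~\ref{thm:split} and Proposition~\ref{prop:transfer}). From $v$ lines with angle $1/\theta$ in $\R^d$ it produces, for \emph{every} large odd $a$, about $(a/\theta)^2v$ lines with angle $1/a$ in dimension about $(a/\theta)^2d$.

\item[(C2)] We prove that the relative bound is asymptotically sharp, even after the trivial term $r$ is subtracted (Theorem~\ref{thm:main}). For odd $a$,
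\[
s_{1/a}(r)-r~=~(1+o(1))\,\frac{r(r-1)}{a^2-r}\qquad\text{if } r/a\to\infty\text{ and } r\le a^2-a^{21/11}.
\]
This also gives the asymptotically optimal packings of $N$ lines in $\R^r$ whenever $N-r\to\infty$ and $N=o(r^{23/22})$ (Corollary~\ref{cor:welch}).

\item[(C3)] We prove that the second bound in \eqref{eq:two} has the right order of magnitude for every large odd $a$ once $r\ge a^{3.525}$, and we give superlinear lower bounds in the range between (Theorem~\ref{thm:above}). Hence the theorems of Neumann, Lemmens--Seidel and Balla are the only obstructions to $s_\alpha(r)/r\to\infty$ (Corollary~\ref{cor:iff}).
\end{itemize}

These results concern $s_\alpha(r)$. They do not improve the known bounds on $s(r)$, and they do not decide whether Gerzon's bound $r(r+1)/2$ is attained infinitely often.

Several ingredients are borrowed. Real mutually unbiased bases were built from nets and Hadamard matrices by \citet{WB}. Unbiased bases become equiangular when one coordinate is appended for each basis \citep{deCaen,JW,GKMS}. Our construction appends instead a second equiangular set for each basis, and the angle of that set absorbs the arithmetic of $a$. The appended sets come from the two-weight codes of elliptic quadrics \citep{CK}, with some points deleted. Our starting configurations modify the Steiner frames, and the blow-up in Subsection~\ref{sub:blow} is in the spirit of \citet{BC}.

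\bigskip\noindent
{\bf Organization.}
Section~\ref{sec:review} states the results we quote. Section~\ref{sec:split} develops the constructions and combines them when $r/a^2$ stays away from $0$ and $1$. Section~\ref{sec:ends} treats the two ends of the range. The main theorems, their corollaries and a conjecture are in Section~\ref{sec:main}. Three lemmas from Section~\ref{sec:split} are proved in Appendices~\ref{app:quadric}--\ref{app:blow}.

\section{Review of upper bounds and existence theorems}\label{sec:review}

\begin{theorem}\label{thm:upper}
Let $0<\alpha<1$ and $a=1/\alpha$.
\begin{itemize}
\item[\rm(1)] {\rm(Neumann; see \citealp{LS})} If $a$ is not an odd integer, then $s_\alpha(r)\le2r$.
\item[\rm(2)] {\rm\citep{LS}} If $r<a^2$, then $s_\alpha(r)\le \dfrac{r(a^2-1)}{a^2-r}=r+\dfrac{r(r-1)}{a^2-r}$.
\item[\rm(3)] {\rm\citep[Theorem 1.1]{Balla}} For all $r$, $s_\alpha(r)\le\max\{\binom{a^2-1}{2},\,2r\}$.
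\end{itemize}
\end{theorem}

Throughout the paper we fix the exponents
\[
\beta=\frac{21}{40}=0.525,\qquad \gamma=\frac{2+\beta}{4}=\frac{101}{160},\qquad \eta=2-\beta-2\gamma=\frac{17}{80}.
\]
An even integer $M$ is a \emph{Hadamard order} if some $M\times M$ matrix $W$ with entries $\pm1$ satisfies $WW^\top=MI$.

\begin{theorem}\label{thm:exist}
\leavevmode
\begin{itemize}
\item[\rm(1)] {\rm\citep{BHP}} For all large $x$ there is a prime in $[x-x^\beta,x]$.
\item[\rm(2)] {\rm\citep{Paley}} If $p$ is an odd prime, then $2(p+1)$ is a Hadamard order.
\item[\rm(3)] {\rm\citep{Wilson}} Let $\Gamma$ be a graph with $e\ge1$ edges. For all large $v\equiv1\pmod{2e}$, the edges of the complete graph $K_v$ can be partitioned into copies of $\Gamma$.
\end{itemize}
\end{theorem}

Applying (1) at $x/2-1$ and then (2) gives the following.

\begin{lemma}\label{lem:had}
For all large $x$ there is a Hadamard order in $[x-2x^\beta,x]$.
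\end{lemma}

\section{Norm splitting}\label{sec:split}

\subsection{Gramian matrices and $a$-systems}

We rescale so that the inner products are $\pm1$. Squared norms then add under direct sums.

\begin{definition}
Let $a$ be a positive integer. An \emph{$a$-system of size $N$} is a list of real vectors $x_1,\dots,x_N$ with $\ip{x_i}{x_i}=a$ and $\ip{x_i}{x_j}=\pm1$ for $i\ne j$. We write $D(a,N)$ for the least dimension containing such a list.
\end{definition}

A \emph{Seidel matrix} is a symmetric matrix with zero diagonal and all other entries $\pm1$. The Gramian matrices of $a$-systems are exactly the positive semidefinite matrices $S+aI$ with $S$ a Seidel matrix, and $D(a,N)$ is the least rank of such a matrix of order $N$. We use the following facts without comment.
\begin{itemize}
\item For $a\ge2$, we have $s_{1/a}(r)\ge N$ if and only if $D(a,N)\le r$.
\item $D(a,N)$ is nondecreasing in $N$. Also $D(a,N)\le N$, because $(a-1)I+J$ is positive semidefinite. Here $J$ is the all-ones matrix.
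\item $D(1,N)=1$, by repeating one vector, and $D(a,a+1)\le a$, by the regular simplex.
\end{itemize}

\subsection{Systems from elliptic quadrics}

We first need, for every large odd $a$, an $a$-system whose size is much larger than its dimension. The next lemma is proved in Appendix~\ref{app:quadric}.

\begin{lemma}\label{lem:quadric}
Let $q$ be an odd prime, let $j\ge1$ and $e\ge0$ be integers, and put $m=j(q-1)+e$. Then
\[
D(2m+1,\,q^4)~\le~2(j+e)q^3 .
\]
\end{lemma}

\begin{proposition}\label{prop:sparse}
There is an absolute constant $C_1$ such that $D(a,N)\le C_1aN^{\gamma}$ for all odd $a$ and all $N\le(a/5)^4$.
\end{proposition}

\begin{proof}
As $D(a,N)\le N$, we may assume that $N$ is large. Write $a=2m+1$ and $Q=2N^{1/4}$, so that $Q\le m$. Put $j=\lfloor m/Q\rfloor$ and $x=m/j$. Then $Q\le x<2Q$. Choose a prime $q\in[x-x^\beta,x]$ and put $e=m-j(q-1)$. We have $q^4\ge(x/2)^4\ge N$ and $0\le e\le j(x^\beta+1)$. By Lemma~\ref{lem:quadric},
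\[
D(a,N)\le 2j(x^\beta+2)x^3\le 6m\,x^{2+\beta}=O(aN^\gamma).\qedhere
\]
\end{proof}

\subsection{Changing the norm}

The central construction splits the norm as $a=\theta M+t$. The vectors come in $v$ blocks. The part of norm $\theta M$ supplies the inner products between different blocks, and the part of norm $t$ supplies those inside a block.

\begin{theorem}\label{thm:split}
Let $\theta,t,v$ be positive integers, $M$ a Hadamard order, and $q$ a prime with $v\le q\le M$. Then
\begin{equation}\label{eq:split}
D(\theta M+t,\;vqM)~\le~q^2D(\theta,v)+vq(M-q)+v\,D(t,qM).
\end{equation}
\end{theorem}

\begin{proof}
Fix $Z\subseteq\F_q$ with $|Z|=v$, and a $\theta$-system $(h_z)_{z\in Z}$ in dimension $D(\theta,v)$. Let $W$ be a Hadamard matrix of order $M$, and label $q$ of its columns by the elements of $\F_q$. Let $(e_p)_{p\in\F_q^2}$ be an orthonormal basis of $\R^{q^2}$. For $z\in Z$, $b\in\F_q$ and $1\le i\le M$, define three vectors.
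\begin{itemize}
\item Let $u_{z,b,i}=\sum_{y\in\F_q}W_{iy}\,e_{(y,\,zy+b)}$. Its support is a line of slope $z$ in $\F_q^2$.
\item Let $u'_{z,b,i}$ consist of the other $M-q$ entries of row $i$ of $W$, placed in a copy of $\R^{M-q}$ reserved for the pair $(z,b)$.
\item For each $z$, let $(w_{z,b,i})_{b,i}$ be a $t$-system of size $qM$, placed in a copy of $\R^{D(t,qM)}$ reserved for $z$.
\end{itemize}
The reserved spaces are mutually orthogonal. The $vqM$ vectors
\[
x_{z,b,i}~=~(h_z\otimes u_{z,b,i})\ \oplus\ \sqrt\theta\,u'_{z,b,i}\ \oplus\ w_{z,b,i}
\]
lie in a space whose dimension is the right side of \eqref{eq:split}.

Suppose $z\ne z'$. Then only the first summands contribute to the inner product. The two lines meet in exactly one point, say with first coordinate $y$, so
\[
\ip{x_{z,b,i}}{x_{z',b',i'}}=\ip{h_z}{h_{z'}}\,W_{iy}W_{i'y}=\pm1 .
\]
Suppose $z=z'$. If $b\ne b'$, the lines are disjoint and the first two summands contribute $0$. If $b=b'$, they contribute $\theta(WW^\top)_{ii'}$. Hence
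\[
\ip{x_{z,b,i}}{x_{z,b',i'}}=\theta M\,\delta_{bb'}\delta_{ii'}+\ip{w_{z,b,i}}{w_{z,b',i'}} .
\]
This equals $\theta M+t$ if $(b,i)=(b',i')$, and $\pm1$ otherwise.
\end{proof}

Proposition~\ref{prop:sparse} applies to every odd $t$. We can therefore choose $M$ first and let $t$ be the remainder.

\begin{proposition}\label{prop:transfer}
Fix a positive integer $\theta$. For every sufficiently large odd $a$ there is an integer $n=(1-o(1))a^2/\theta^2$ such that
\[
D(a,vn)~\le~\frac{a^2}{\theta^2}\,D(\theta,v)+O_\theta\!\left(va^{2-\eta}\right)\qquad\text{for all } 1\le v\le \frac{a}{2\theta}.
\]
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:had} with $x=(a-a^\beta)/\theta$ to get a Hadamard order $M$. Put $t=a-\theta M$. Then $t$ is odd and $a^\beta\le t\le(1+2\theta)a^\beta$. Choose a prime $q\in[M-M^\beta,M]$ and put $n=qM$. Both $q$ and $M$ are at most $a/\theta$ and are asymptotic to $a/\theta$. In particular $v\le q$.

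Since $4\beta>2$, we have $n\le a^2\le(t/5)^4$ for large $a$. Proposition~\ref{prop:sparse} gives
\[
D(t,n)=O_\theta(a^{\beta+2\gamma})=O_\theta(a^{2-\eta}).
\]
Also $q(M-q)\le a^{1+\beta}\le a^{2-\eta}$. Now apply Theorem~\ref{thm:split}.
\end{proof}

\begin{corollary}\label{cor:dense}
There is an absolute constant $C_2$ such that, for all large odd $a$ and $a^2\le N\le a^3/5$,
\[
D(a,N)~\le~a^2+C_2Na^{-\eta}.
\]
\end{corollary}

\begin{proof}
Take $\theta=1$ and $v=\lceil 2N/a^2\rceil$ in Proposition~\ref{prop:transfer}. Then $vn\ge N$, $v\le a/2$ and $v\le 3N/a^2$.
\end{proof}

\subsection{Seeds}

Proposition~\ref{prop:transfer} needs only one good system for each ratio $r/a^2$, and the norm of that system is unrestricted. We call such a system a \emph{seed}. Seeds are built in Appendix~\ref{app:seed} from boundaries of simplices.

\begin{lemma}\label{lem:seed}
For every rational $c\in(0,1)$ and every $\varepsilon>0$, there are positive integers $\theta$ and $v$ with
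\[
v\ge\Big(\frac{c}{1-c}-\varepsilon\Big)\theta^2\qquad\text{and}\qquad D(\theta,v)\le(c+\varepsilon)\theta^2 .
\]
\end{lemma}

\subsection{Blowing up}\label{sub:blow}

When $r=o(a^2)$, the excess $s_{1/a}(r)-r$ is $o(r)$, so we need precise control of the number of vectors. The next lemma provides it while preserving the nullity of the Gramian matrix. Its proof is in Appendix~\ref{app:blow}.

\begin{lemma}\label{lem:blow}
Let $a_0$ and $a$ be odd, and let $j$ be an even positive integer with $|a-ja_0|<j$. If $N\ge jN_0$ and $j+4\sqrt N\le a$, then
\[
N-D(a,N)~\ge~N_0-D(a_0,N_0).
\]
\end{lemma}

\subsection{A procedure: assembling the constructions}

Suppose that $r/a^2$ is close to $c\in(0,1)$. We proceed as follows.
\begin{itemize}
\item Take a seed for a ratio slightly below $c$. Let $\theta$ be its norm.
\item Write $a=\theta M+t$, with $M$ a Hadamard order and $t$ of order $a^\beta$.
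\item Build a $t$-system from elliptic quadrics.
\item Join the two systems by Theorem~\ref{thm:split}.
\end{itemize}
From now on, limits are taken along a sequence of pairs $(a,r)$ with $a$ odd and $a\to\infty$.

\begin{proposition}\label{prop:mid}
If $r/a^2\to c\in(0,1)$, then $s_{1/a}(r)-r\ge(1-o(1))\,r^2/(a^2-r)$.
\end{proposition}

\begin{proof}
Fix $\varepsilon>0$. Lemma~\ref{lem:seed}, applied to a rational number slightly less than $c$, gives fixed $\theta$ and $v$ with $D(\theta,v)<c\theta^2$ and $v\ge(c/(1-c)-\varepsilon)\theta^2$. By Proposition~\ref{prop:transfer}, $D(a,vn)\le r$ for large $a$, where $vn=(1-o(1))va^2/\theta^2$. As $\varepsilon$ was arbitrary,
\[
\liminf\frac{s_{1/a}(r)-r}{a^2}\ \ge\ \frac{c}{1-c}-c\ =\ \frac{c^2}{1-c}\ =\ \lim\frac{r^2}{a^2(a^2-r)}.\qedhere
\]
\end{proof}

\begin{example}
Let $r=\lfloor 3a^2/5\rfloor$. The relative bound allows about $5r/2$ lines. The seed is built from the ten vectors $e_i-e_j$, $1\le i<j\le5$, which span a space of dimension $4$. The procedure carries the ratio $10/4$ over to all large odd $a$, so $s_{1/a}(r)=(5/2+o(1))r$.
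\end{example}

\section{Lower bounds at the two ends of the range}\label{sec:ends}

\begin{proposition}\label{prop:low}
If $r/a\to\infty$ and $r/a^2\to0$, then $s_{1/a}(r)-r\ge(1-o(1))\,r^2/(a^2-r)$.
\end{proposition}

\begin{proof}
Fix a positive integer $\theta$. Since $a^2/r\to\infty$, we can choose an even integer
\[
j=(1+o(1))\,\frac{(\theta+2)a^2}{\theta^2r}.
\]
Then $j=o(a)$. The odd number $a$ is not a multiple of $j$, so there is an odd $a_0$ with $|a-ja_0|<j$. It satisfies $a_0=(1+o(1))a/j\to\infty$.

Apply Proposition~\ref{prop:transfer} to $a_0$ with $v=\theta+1$, using $D(\theta,\theta+1)\le\theta$. We obtain an integer $N_0=(1+o(1))(\theta+1)a_0^2/\theta^2$ with
\[
k:=N_0-D(a_0,N_0)\ \ge\ (1-o(1))\frac{a_0^2}{\theta^2}\ =\ (1-o(1))\frac{\theta^2}{(\theta+2)^2}\cdot\frac{r^2}{a^2}.
\]
Moreover $jN_0=(1+o(1))\frac{\theta+1}{\theta+2}\,r\le r$. Put $N=r+k$. Then $jN_0\le N\le2r$, so $j+4\sqrt N=o(a)$. Lemma~\ref{lem:blow} gives $D(a,N)\le r$, that is, $s_{1/a}(r)\ge r+k$. Finally let $\theta\to\infty$.
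\end{proof}

Near $r=a^2$ the relative bound is very sensitive to $r$, and a fixed seed is not accurate enough. With $\theta=1$, the right side of \eqref{eq:split} is about $(a-t)^2+vt^2$. We choose $t$ near $a/v$, which nearly minimizes this expression.

\begin{proposition}\label{prop:high}
If $r/a^2\to1$ and $r\le a^2-a^{21/11}$, then $s_{1/a}(r)-r\ge(1-o(1))\,r^2/(a^2-r)$.
\end{proposition}

\begin{proof}
Write $r=a^2-a^2/\rho$. Then $\rho\to\infty$ and $\rho\le a^{1/11}$. Fix $\varepsilon\in(0,1)$ and put $v=\lfloor(1-\varepsilon)\rho\rfloor$. Apply Lemma~\ref{lem:had} with $x=a-a/v$ to get a Hadamard order $M$. Put $t=a-M$, and choose a prime $q\in[M-M^\beta,M]$. Then $t$ is odd, $t\ge a/v\ge a^{10/11}$, and
\[
t=(1+o(1))\frac av,\qquad qM=(1-o(1))a^2 .
\]

We bound the three terms of \eqref{eq:split} with $\theta=1$. First,
\[
q^2\le(a-t)^2=a^2-(2+o(1))\frac{a^2}{v}.
\]
Second, $vq(M-q)\le va^{1+\beta}=o(a^2/v)$, because $v^2\le a^{2/11}$. Third, $t^2\le a^2\le t^3/5$ for large $a$, so Corollary~\ref{cor:dense} gives
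\[
D(t,qM)\le D(t,a^2)\le t^2+C_2a^2t^{-\eta}\le t^2\left(1+C_2v^2t^{-\eta}\right).
\]
Here $v^2t^{-\eta}\le a^{2/11-17/88}=a^{-1/88}$. Hence $vD(t,qM)\le(1+o(1))a^2/v$.

Adding the three bounds, we find for large $a$ that
\[
D(a,vqM)\le a^2-(1+o(1))\frac{a^2}{v}\le a^2-\frac{a^2}{\rho}=r .
\]
Thus $s_{1/a}(r)\ge(1-\varepsilon-o(1))\rho a^2$. The claim follows, since $r=o(\rho a^2)$ and $r^2/(a^2-r)\le\rho a^2$.
\end{proof}

\section{Main results and conjecture}\label{sec:main}

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$ there is a $K$ such that, for every odd $a$ and every integer $r$ with $Ka\le r\le a^2-a^{21/11}$,
\[
(1-\varepsilon)\,\frac{r(r-1)}{a^2-r}~\le~s_{1/a}(r)-r~\le~\frac{r(r-1)}{a^2-r}.
\]
\end{theorem}

\begin{proof}
The upper bound is Theorem~\ref{thm:upper}(2). If the lower bound fails for every $K$, there is a sequence of counterexamples with $r/a\to\infty$. As $r<a^2$, this forces $a\to\infty$. Pass to a subsequence along which $r/a^2$ converges to some $c\in[0,1]$. This contradicts Proposition~\ref{prop:low} if $c=0$, Proposition~\ref{prop:mid} if $0<c<1$, and Proposition~\ref{prop:high} if $c=1$.
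\end{proof}

\begin{theorem}\label{thm:above}
There is an absolute constant $c>0$ such that the following hold for all large odd $a$.
\begin{itemize}
\item[\rm(1)] If $r\ge a^2-a^{21/11}$, then $s_{1/a}(r)\ge c\min\{a^4,\,a^{1/11}r\}$.
\item[\rm(2)] If $r\ge a^{3.525}$, then
\[
\max\Big\{(1-o(1))\frac{a^4}{16},\ r\Big\}~\le~s_{1/a}(r)~\le~\max\Big\{\frac{a^4}{2},\ 2r\Big\}.
\]
\end{itemize}
\end{theorem}

\begin{proof}
(1) There are three cases. If $r\le2a^2$, Theorem~\ref{thm:main} in dimension $\lfloor a^2-a^{21/11}\rfloor$ already gives $(1-o(1))a^{23/11}\ge a^{1/11}r/3$ lines.

If $2a^2\le r\le a^{32/11}$, put $N=\lfloor a^{1/11}r/5\rfloor$. Then $a^2\le N\le a^3/5$, and Corollary~\ref{cor:dense} gives $D(a,N)\le a^2+C_2a^{1/11-\eta}r\le r$.

If $r\ge a^{32/11}$, put $N=\lfloor\min\{(a/5)^4,\,a^{1/11}r\}\rfloor$. By Proposition~\ref{prop:sparse},
\[
D(a,N)/r\le C_1a^{1+\gamma/11}r^{\gamma-1}\le C_1a^{(33\gamma-21)/11}.
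\]
This tends to $0$, because $\gamma=101/160<7/11$.

(2) The upper bound follows from Theorem~\ref{thm:upper}(3), and $s_{1/a}(r)\ge r$ always holds. Write $a=2m+1$ and choose a prime $q\in[m-m^\beta,m]$. Lemma~\ref{lem:quadric} with $j=1$ and $e=m-q+1$ gives $D(a,q^4)\le2(m^\beta+2)m^3\le a^{3+\beta}$. Here $q^4=(1-o(1))a^4/16$.
\end{proof}

\begin{corollary}\label{cor:iff}
Along any sequence of pairs $(\alpha,r)$ with $0<\alpha<1$ and $r\to\infty$, we have $s_\alpha(r)/r\to\infty$ if and only if
\[
1/\alpha\text{ is eventually an odd integer},\qquad \liminf\alpha^2r\ge1,\qquad\text{and}\qquad\alpha^4r\to0 .
\]
\end{corollary}

\begin{proof}
The three conditions are necessary by the three parts of Theorem~\ref{thm:upper}. Suppose they hold. Then $a=1/\alpha\to\infty$. For the terms with $r\ge a^2-a^{21/11}$, use Theorem~\ref{thm:above}(1). Along the other terms $r/a^2\to1$, and Theorem~\ref{thm:main} applies.
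\end{proof}

Let $\mu(r,N)$ be the minimum of $\max_{i\ne j}|\ip{x_i}{x_j}|$ over all unit vectors $x_1,\dots,x_N\in\R^r$. The bound of \citet{Welch} states that $\mu(r,N)\ge\sqrt{(N-r)/(r(N-1))}$ for $N>r$. \citet{BC} studied $\mu(r,N)$ with emphasis on the case where $N-r$ is fixed.

\begin{corollary}\label{cor:welch}
If $r\to\infty$, $N-r\to\infty$ and $N=o(r^{23/22})$, then
\[
\mu(r,N)=(1+o(1))\sqrt{\frac{N-r}{r(N-1)}},
\]
and this asymptotic value is achieved by equiangular sets.
\end{corollary}

\begin{proof}
Put $k=N-r$ and $w=\sqrt{r(N-1)/k}$. Then $w^2-r=r(r-1)/k$ and $r^2/w^2\ge\min\{r,k\}/2\to\infty$. Fix $\varepsilon\in(0,1/2)$ and let $a$ be the largest odd integer not exceeding $(1-\varepsilon)w$. By Welch's bound, it suffices to show that eventually $s_{1/a}(r)\ge N$.

If $r\le a^2-a^{21/11}$, then $a^2-r\le(1-\varepsilon)^2(w^2-r)$. So Theorem~\ref{thm:main} gives $s_{1/a}(r)-r\ge(1-o(1))k/(1-\varepsilon)^2\ge k$. Otherwise, since $a\ge\sqrt r/2$, Theorem~\ref{thm:above}(1) gives at least a constant times $r^{23/22}$ lines, which exceeds $N$.
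\end{proof}

\begin{remark}
Theorem~\ref{thm:main} needs some restriction at each end. For $r<a$, the relative bound forces $s_{1/a}(r)-r=0$. For $r=a^2-1$, the relative bound is about $a^4$, while Theorem~\ref{thm:upper}(3) allows only about $a^4/2$ lines.
\end{remark}

The exponent $21/11$ comes from the method. Steiner frames attain the relative bound for special $a$ with $a^2-r$ of order $a$, which suggests the following.

\begin{conjecture}
For every fixed $\delta>0$, Theorem~\ref{thm:main} holds with $a^{21/11}$ replaced by $a^{1+\delta}$.
\end{conjecture}

\appendix

\section{Proof of Lemma~\ref{lem:quadric}}\label{app:quadric}

If $j+e>q/2$, the claim follows from $D(a,N)\le N$. So assume $j+e\le q/2$.

An elliptic quadric in $PG(3,q)$ has $q^2+1$ points. Each of its $q^2+1$ tangent planes meets it in one point, and every other plane meets it in $q+1$ points. The space $PG(3,q)$ is a disjoint union of $q+1$ elliptic quadrics \citep{Ebert}. To see this, identify $\F_q^4$ with $\F_{q^4}$ and consider the quadratic forms $x\mapsto\varphi(x^{q^2+1})$. Here $\varphi:\F_{q^2}\to\F_q$ runs over the $q+1$ nonzero linear functionals up to scalars. These forms are nondegenerate, each has $(q-1)(q^2+1)$ nonzero zeros, and each $x\neq0$ is a zero of exactly one of them.

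Let $\Omega$ be the union of $j$ of these quadrics with $e$ points deleted, so that $|\Omega|=j(q^2+1)-e$. Join distinct $x,y\in\F_q^4$ when $x-y$ spans a point of $\Omega$. Let $A$ be the adjacency matrix of this graph, and put
\[
G=2(mI-A)+J .
\]
The diagonal entries of $G$ are $2m+1$ and the others are $\pm1$. The additive characters of $\F_q^4$ form an eigenbasis of $G$. The trivial character has eigenvalue
\[
2m-2(q-1)|\Omega|+q^4\ \ge\ q^4-2jq^3\ \ge\ 0 .
\]

A nontrivial character has the form $x\mapsto\exp(2\pi i f(x)/q)$ for a nonzero linear functional $f$. Let $\Pi$ be the plane $f=0$. The sum of the character over the nonzero vectors of a projective point is $q-1$ if the point lies in $\Pi$, and $-1$ otherwise. So the corresponding eigenvalue of $A$ is
\[
q\,|\Omega\cap\Pi|-|\Omega|\ \le\ qj(q+1)-j(q^2+1)+e\ =\ m .
\]
Equality holds unless $\Pi$ is tangent to one of the $j$ quadrics or contains a deleted point. Since $J$ annihilates the nontrivial characters, $G$ is positive semidefinite, and
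\[
\operatorname{rank}G\ \le\ 1+j(q^2+1)(q-1)+e(q^3-1)\ \le\ (j+e)q^3 .\qquad\Box
\]

\section{Proof of Lemma~\ref{lem:seed}}\label{app:seed}

Write $c=1-b/n$ with integers $1\le b<n$. Take orthonormal vectors $e_\tau$ indexed by the $(b-1)$-subsets $\tau$ of $\{1,\dots,n\}$. For each $b$-subset $\sigma=\{i_1<\dots<i_b\}$, form the simplicial boundary
\[
\partial\sigma=\sum_{l=1}^b(-1)^{l-1}e_{\sigma\setminus\{i_l\}} .
\]
Then $\ip{\partial\sigma}{\partial\sigma}=b$. For $\sigma\ne\sigma'$, the inner product $\ip{\partial\sigma}{\partial\sigma'}$ is $\pm1$ if $|\sigma\cap\sigma'|=b-1$, and $0$ otherwise. Let $\Gamma$ be the graph on the $b$-subsets that joins the pairs of the first kind. It is regular of degree $b(n-b)$.

If $1\notin\sigma$, the identity $\partial\partial(\sigma\cup\{1\})=0$ expresses $\partial\sigma$ through boundaries of $b$-sets containing $1$. So the vectors $\partial\sigma$ span a space $E$ with
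\[
\dim E\le\binom{n-1}{b-1}=\frac bn\binom nb .
\]

By Theorem~\ref{thm:exist}(3), for infinitely many $u$ the edges of $K_u$ can be partitioned into copies of $\Gamma$. Each vertex then lies in exactly $R=(u-1)/(b(n-b))$ copies, and there are $uR/\binom nb$ copies in all. Give each copy $\Delta$ its own copy of $E$. If a vertex $z$ plays the role of $\sigma$ in $\Delta$, let $g_{\Delta,z}$ be the vector $\partial\sigma$ in that space.

By Lemma~\ref{lem:had} there is a Hadamard matrix $W$ of order $M\ge R$ with $M=(1+o(1))R$ as $u\to\infty$. For a vertex $z$, list the copies containing it as $\Delta_1(z),\dots,\Delta_R(z)$. For $1\le i\le M$ put
\[
x_{z,i}=\sum_{l=1}^RW_{il}\,g_{\Delta_l(z),z}\ \oplus\ \big(\sqrt b\,W_{i,R+1},\dots,\sqrt b\,W_{iM},\,1\big).
\]
The second summand lies in a copy of $\R^{M-R+1}$ reserved for $z$. All the spaces introduced are mutually orthogonal.

For a single vertex $z$ we get $\ip{x_{z,i}}{x_{z,i'}}=bM\delta_{ii'}+1$. For $z\ne z'$, a copy $\Delta$ containing both vertices contributes $\pm1$ to $\ip{x_{z,i}}{x_{z',i'}}$ if $zz'$ is an edge of $\Delta$, and $0$ otherwise. Exactly one copy has this edge. So the vectors $x_{z,i}$ form a $\theta$-system of size $v=uM$ with $\theta=bM+1$, and
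\[
D(\theta,v)\le\frac bn\,uR+u(M-R+1)=(1-c+o(1))\,v .
\]
Finally,
\[
\frac{v}{\theta^2}=(1+o(1))\frac{u}{b^2R}\ \longrightarrow\ \frac{n-b}{b}=\frac{c}{1-c}.
\]
Taking $u$ large proves the lemma. \hfill$\Box$

\section{Proof of Lemma~\ref{lem:blow}}\label{app:blow}

Let $S_0$ be a Seidel matrix of order $N_0$ such that $S_0+a_0I$ is positive semidefinite with nullity $k=N_0-D(a_0,N_0)$.

The number $(j-1+a-ja_0)/2$ is an integer between $0$ and $j-1$. Since $j$ is even, there is a regular graph of this degree on $j$ vertices. Let $T$ be its Seidel matrix, with $-1$ on the edges. Every row of $T$ sums to $ja_0-a$, and its operator norm satisfies $\|T\|\le j-1$. The matrix
\[
S_1=S_0\otimes J_j+I\otimes T
\]
is a Seidel matrix of order $jN_0$. On the subspace $U=\R^{N_0}\otimes\mathbf 1_j$, the matrix $S_1+aI$ acts as $j(S_0+a_0I)$. On the orthogonal complement of $U$, the matrix $S_1$ acts as $I\otimes T$.

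It remains to add $N-jN_0$ rows and columns. Take a symmetric Sylvester--Hadamard matrix whose order lies in $[N,2N)$. All its submatrices have norm at most $\sqrt{2N}$. Let $P_0$ be a submatrix with $jN_0/2$ rows and $N-jN_0$ columns, and put $P=P_0\otimes(1,-1)^\top$. Then $\|P\|\le2\sqrt N$, and the columns of $P$ are orthogonal to $U$ because $j$ is even. Let $B$ be a principal submatrix of order $N-jN_0$ with its diagonal replaced by zeros, so that $\|B\|\le\sqrt{2N}+1$. Then
\[
S=\begin{pmatrix}S_1&P\\ P^\top&B\end{pmatrix}
\]
is a Seidel matrix of order $N$.

The subspace $U\oplus0$ is invariant under $S$, and on it $S+aI$ is positive semidefinite with nullity $k$. On its orthogonal complement, $S$ has norm at most
\[
\max\{\|T\|,\|B\|\}+\|P\|\ \le\ j+4\sqrt N\ \le\ a .
\]
Hence $S+aI$ is positive semidefinite with nullity at least $k$, and $D(a,N)\le N-k$. \hfill$\Box$

\end{document}
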